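# Homotopy direct factors of closed symplectic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which spaces $X$ have a product $X\times F$ that is homotopy equivalent to a closed symplectic manifold. The only restrictions are the obvious ones, which come from Poincaré duality, the almost complex structure and the symplectic class. The fundamental group is arbitrary, and $F$ can always be taken to be the product of a torus with one fixed simply connected 6–manifold.

**AMS Classification** 53D35, 57R17; 57P10, 57R67

**Keywords** Symplectic manifold, Poincaré complex, Donaldson hypersurface, Lagrangian immersion, Dehn twist

## 1 Introduction

A closed symplectic $2n$–manifold is almost complex and carries a class $a\in H^2$ with $a^n\neq0$. Thurston [29] proposed the converse.

**Conjecture.** *A closed almost complex $2n$–manifold with a class $a\in H^2$ such that $a^n\ne0$ is symplectic.*

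This fails for $n=2$ by the work of Taubes [27]. For $n\geq3$ it is open. So is the weaker question of whether a symplectic form puts any further restriction on the homotopy type (see [16] and [22]).

The known realization results prescribe only part of the topology. Gompf [14] realized every finitely presented fundamental group, and Babenko and Taimanov [4] found simply connected nonformal examples. Fine and Panov [10] showed that every closed oriented manifold of even dimension is dominated by a symplectic one. Eliashberg and Murphy [9] produce forms with one singular point on certain connected sums. Gironella, Moreno, Presas and Toussaint have proposed a stable version of the conjecture, in which one may multiply by $T^2$. They announced results for manifolds that already contain a positive symplectic divisor [24]. I know of no written account of that work, and it is not used here.

We solve the stable problem for homotopy types.

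**Theorem 1.1.** *There is a closed simply connected symplectic 6–manifold $Y$ such that the following are equivalent for every connected CW complex $X$.*

(F) *$X\times F$ is homotopy equivalent to a closed symplectic manifold for some CW complex $F$.*

(Y) *$X\times T^k\times Y$ is homotopy equivalent to a closed symplectic manifold for some $k$.*

(P) *$X$ is a finitely dominated orientable Poincaré complex, its Spivak fibration reduces to a complex vector bundle, and its top rational cohomology is spanned by a product of classes of degrees one and two.*

The Spivak condition holds for every stably almost complex manifold. The torus serves only to reduce Theorem 1.1 to the next statement.

**Theorem 1.2.** *Let $X$ be a finite connected orientable Poincaré complex of dimension $2n$, with $n\geq4$ even, whose Spivak fibration reduces to a complex vector bundle. Suppose that $a\in H^2(X;\mathbb Z)$ and $a^n\ne0$. Then $X\times Y$ is homotopy equivalent to a closed symplectic manifold whose symplectic class restricts to $a$ on $X$.*

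**Remark.** For other values of $n\geq2$, apply the theorem to $X\times S^2$ or $X\times S^2\times S^2$. Thus the single simply connected factor $S^2\times S^2\times Y$ works for every manifold in Thurston's conjecture.

**Remark.** The conjecture itself is not settled here, nor is its stable version up to diffeomorphism. The construction changes Pontryagin classes.

The proof starts from a symplectic manifold that differs from $X$ only by extra homology in the middle dimension. We enlarge it until it has a symplectomorphism $\psi$ with $\psi-1$ invertible on the extra homology. That homology then disappears in the mapping torus of $\psi$, much as the homology of a fibre surface does in knot surgery [11]. Finally we kill the new loops without bringing it back. Each stage uses an operation that removes double points of Lagrangian immersions by adding genus along a symplectic hypersurface.

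Section 2 collects the results we quote, and Sections 3 and 4 set up the operation. The three stages occupy Sections 5, 6 and 7. Theorem 1.1 is deduced in Section 8.

Manifolds are smooth and oriented. Put $\Lambda=\mathbb Z[\pi_1X]$. A space with a given map to $X$ has its homology taken with coefficients in $\Lambda$. A *$\Lambda$–equivalence* is a map that induces an isomorphism on this homology.

## 2 Background

### 2.1 Degree one maps and Dehn twists

If $f$ is a degree one map of Poincaré pairs, then $f_*$ is split by the transfer $f^!$. Its kernel $K_*(f)$ is orthogonal to the image of $f^!$ under the $\Lambda$–valued intersection form $\langle\ ,\ \rangle$. If $f$ is an isomorphism on $\pi_1=\pi_1X$ and $K_i(f)=0$ for $i<j$, then $f$ is $j$–connected.

**Lemma 2.1** (Wall [30, Chapters 2 and 5]). *Let $W$ be a compact $2j$–manifold, $j\ge3$. Let $f$ be a $j$–connected degree one map from $W$ to a finite Poincaré pair with fundamental group $\pi_1X$, and suppose that $f$ is a $\Lambda$–equivalence on the boundary. Then $K_*(f)$ is concentrated in degree $j$, finitely generated and stably free, and its intersection form is nonsingular. Its elements are represented by spheres that are null-homotopic in the target.*

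The Dehn twist $\tau$ along a Lagrangian $j$–sphere $L$ acts trivially on homology outside degree $j$. In degree $j$,
$$\tau(x)=x+\kappa\langle x,L\rangle L,$$
where $\kappa=\pm1$ depends only on $j$. For even $j$ this is a reflection, and $\langle L,L\rangle=-2\kappa$. If $f|_L$ is null-homotopic, then $f\tau\simeq f$ relative to the boundary, since $f$ can be made constant near $L$.

### 2.2 Positive sections and fibred hypersurfaces

For a complex covector $u$ on a symplectic vector space, write $\{u\}$ for the Poisson pairing of $\operatorname{Re}u$ with $\operatorname{Im}u$. Call $u$ *positive* if $\{u\}>0$. For a compatible complex structure this means $|u^{1,0}|>|u^{0,1}|$.

A section of a complex line bundle is *positive* if its derivative is positive at every zero. Its zero set is then a symplectic hypersurface, and the derivative identifies the normal bundle with the line bundle. A *fibred hypersurface* is a real hypersurface that fibres over $S^1$ with closed symplectic fibres.

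Symplectic manifolds can be glued along any orientation-reversing diffeomorphism of boundary components that matches the restricted 2–forms. We also use the relative form of Thurston's construction, which is proved by the usual partition of unity on the base.

**Lemma 2.2** (Thurston [29]). *Consider a symplectic fibration with closed fibres over a compact surface, and a class on the total space that restricts to the symplectic class of the fibres. A closed 2–form on the boundary that lies in this class and restricts to the fibre forms extends to a symplectic form that restricts to the fibre forms. Any positive multiple of an area form of the base may be added to it.*

### 2.3 Asymptotically holomorphic sections

Let $(V,\omega)$ be compact, with a compatible $J$ and a Hermitian line bundle $\mathcal L$ of curvature $-2\pi i\omega$. Consider sections $s_k$ of $\mathcal L^k$ tensored with a fixed bundle. They are *asymptotically holomorphic* (AH) if $|\nabla^ps_k|$ and $|\nabla^p\bar\partial s_k|$ are $O(k^{p/2})$ for $p\le3$.

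They are *uniformly transverse* along a distribution if there is $\eta>0$ with the following property. Wherever $|s_k|<\eta$, the restriction of $\nabla s_k$ to the distribution has a right inverse of norm at most $(\eta\sqrt k)^{-1}$. This property survives small AH perturbations. Throughout, $k$ is large.

**Theorem 2.3** (Donaldson [7], Auroux [1, 2], Mohsen [23]).

(a) *An AH sequence has arbitrarily small AH perturbations that are uniformly transverse along $V$, along finitely many given closed submanifolds, and along the complex tangencies of finitely many given closed real hypersurfaces.*

(b) *If $V$ is closed, two uniformly transverse AH sequences of sections of $\mathcal L^k$ are homotopic through positive sections. The two may use different $J$.*

(c) *If $V$ is closed of dimension $2d$ and $s_k$ is a uniformly transverse AH sequence of rank one, then the Hessian of $-\log|s_k|$ at each critical point is positive on a subspace of dimension $d$.*

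Part (c) is the computation in the proof of [7, Proposition 39]. The next lemma is a variant of constructions in [3] and [25].

**Lemma 2.4.** *Let $\ell_1,\ell_2$ be closed isotropic submanifolds that meet in one point, at which $JT\ell_1=T\ell_2$. Suppose that $\mathcal L$ has a parallel unit section $e$ over $\Gamma=\ell_1\cup\ell_2$. Then there is an AH sequence $\sigma_k$, supported near $\Gamma$, with $\operatorname{Re}(\sigma_k/e^k)\ge1$ on $\Gamma$.*

*Proof.* Write normal vectors to $\ell_i$ as $(p,z)\in JT\ell_i\oplus(T\ell_i\oplus JT\ell_i)^\perp$. Extend $e|_{\ell_i}$ by parallel transport along normal geodesics. The section
$$\exp(-\pi k|p|^2-\pi k|z|^2/2)\,e^k$$
is holomorphic in the flat model, so after a cutoff it is AH. It equals $e^k$ on $\ell_i$.

On the other submanifold, at distance $\rho$ from the crossing, its modulus is at most $\exp(-ck\rho^2)$ and its phase is $O(k\rho^3)$. Its real part there is therefore at least $-O(k^{-1/2})$. Take twice the sum of the two sections. ∎

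### 2.4 Two $h$–principles

**Theorem 2.5** (Eliashberg–Murphy [9, Theorem 1.1]). *Consider a connected almost symplectic cobordism of dimension at least four between nonempty overtwisted contact manifolds. It has a Liouville structure that induces the given contact structures and is homotopic to the given almost symplectic structure relative to the boundary.*

**Theorem 2.6** (Gromov, Lees; see [8]). *Let $g\colon L^j\to V^{2j}$ be a map with $g^*\omega$ exact, and let an isomorphism $TL\otimes\mathbb C\cong g^*TV$ be given. These data are homotopic to a Lagrangian immersion. If they already come from one near $\partial L$ and $[g^*\omega]=0$ in $H^2(L,\partial L;\mathbb R)$, the homotopy can be fixed near $\partial L$.*

### 2.5 The curve $y^2=x^r$

Let $r\ge3$ be odd. Let $\Sigma$ be the Milnor fibre of $y^2-x^r$, and let $\zeta$ be the monodromy on $H_1(\Sigma;\mathbb Z)$ (see [21]). The characteristic polynomial $(t^r+1)/(t+1)$ takes the value $1$ at $t=1$, so $\zeta-1$ is invertible.

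Up to sign and transposition, the Seifert form is
$$\sigma(\alpha,\beta)=\zeta(\zeta-1)^{-1}\alpha\cdot\beta .$$
It satisfies $\sigma(\alpha,\beta)-\sigma(\beta,\alpha)=\alpha\cdot\beta$. The vanishing cycles form a chain which $\zeta$ shifts up to sign. For adjacent cycles $\delta,\delta'$, suitably oriented,
$$\delta\cdot\delta'=-1,\qquad \zeta\delta\cdot\delta=\pm1,\qquad\sigma(\delta,\delta)=\pm1,\qquad\sigma(\delta,\delta')+\sigma(\delta',\delta)=\pm1.\tag{1}$$
Replacing $(\delta,\delta')$ by $(\delta',-\delta)$ keeps the first equation and changes the last sign.

## 3 Symplectic hypersurfaces and Lagrangian double points

In this section we find a symplectic hypersurface that misses an immersed Lagrangian but passes each double point in a standard way.

Let $L\subset V^{2j}$, $j\ge2$, be an immersed Lagrangian with transverse double points. A *box* at a double point is a symplectic product $P\times D\subset V$, contained in a small ball, with the following properties.

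- $P$ is a plumbing neighbourhood of $\Gamma=\ell_1\cup\ell_2$, where the $\ell_i$ are Lagrangian $(j-1)$–tori that meet transversely in one point.
- $D$ is a 2–disc.
- $L$ meets the box in $(\ell_1\times\gamma_1)\cup(\ell_2\times\gamma_2)$, where the $\gamma_i$ are arcs that cross once.

Boxes exist. Take Darboux coordinates in which the sheets are $\mathbb R^j$ and $i\mathbb R^j$. Choose small tori in the sheets that agree near $0$ with $\mathbb R^{j-1}$ and $i\mathbb R^{j-1}$. The neighbourhoods $T^*(\ell_i\times\mathbb R)=T^*\ell_i\times\mathbb C$ then agree near $0$ with $\mathbb C^{j-1}\times\mathbb C$. We use tori because $\ell_i\cdot\ell_i=0$.

**Proposition 3.1.** *Let $V$ and $\mathcal L$ be as in §2.3. Suppose either that $V$ is closed and $L$ is an immersed union of spheres, or that $\partial V$ is a concave contact sphere and $L$ is an immersed disc, cylindrical near its Legendrian boundary.*

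*After a small perturbation of $L$, there are disjoint boxes at all double points and a positive section $s$ of some $\mathcal L^k$ with the following properties. The zero set $S$ misses $L\cup\partial V$ and meets each box in a slice $P\times\{z\}$. Along $\Gamma\times\{z\}$, the derivative $\nabla s$ takes the product framing of the normal bundle to a framing homotopic to a parallel one.*

*For closed $V$ we can also arrange either of the following.*

(i) *The section $s$ is positive on every fibre of a given fibred hypersurface disjoint from $L$.*

(ii) *The section $s$ is the restriction to $V\times\{0\}$ of a positive section of $(\mathcal L\boxtimes\mathcal O(1))^k$ on $V\times S^2$.*

Mark and Tosun [18] find hypersurfaces that miss a shrunken Weinstein domain in a closed manifold. To allow a concave boundary, we cap the hypersurface with a page of a Giroux–Mohsen open book [13].

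*Proof.* **Step 1: a convex neighbourhood.** Choose a parallel unit section of $\mathcal L$ over each sphere or disc. At a double point the two values differ by a phase. This phase can be varied by replacing one sheet by the graph of $d\chi$, where $\chi$ is a small bump function that is constant near the point. So we may assume that all phases are roots of unity.

Choose boxes in which $D$ is round and the $\gamma_i$ are diameters. Give each box the Liouville form $\lambda_P+\lambda_D$, where $\lambda_P$ restricts to zero on $\Gamma$ and $\lambda_D$ is radial. Take also a collar of $\partial V$. The rest of $L$ is embedded and has Legendrian boundary on these pieces. Attach a thin cotangent neighbourhood of it, as one attaches a Weinstein handle [6].

The result is a regular neighbourhood $U$ of $L\cup\partial V$ with convex outer boundary $\partial_+U$. Its Liouville form $\lambda$ vanishes on $L$. For sufficiently divisible $k$, the choice of phases gives a unit section of $\mathcal L^k$ near $U$ in which
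$$\nabla=d-ik'\lambda,\qquad k'=2\pi k.$$
We use it to regard sections as functions. In each box pick $z\in\partial D$ away from the arcs, so that $\Gamma\times\{z\}\subset\partial_+U$ is Legendrian.

**Step 2: the section.** Near $\partial_+U$ write $\lambda=(1+t)\alpha$, with $\alpha$ a contact form and $U=\{t\le0\}$. Let $\mathcal C=\ker dt\cap\ker\lambda$. Choose $J$ so that $dt+i\lambda$ has type $(1,0)$, so that Lemma 2.4 applies to each $\Gamma\times\{z\}$, and so that the fibres in (i) are $J$–complex. The section $e^{-k't}$ is then holomorphic, because
$$\nabla e^{-k't}=-k'(dt+i\lambda)e^{-k't}.$$

Lemma 2.4 and Theorem 2.3(a) give an AH sequence $s_k$ with $\operatorname{Re}s_k\geq1/2$ on each $\Gamma\times\{z\}$. We take it uniformly transverse along $V$, along $\mathcal C$ on $\partial_+U$, and along the fibres in (i). By the derivative bounds, transversality along $\mathcal C$ persists for $|t|\le3\log k'/k'$, with a constant $\eta<1/8$.

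Let $g(t)$ be $e^{-k't}$, cut off to zero between $t=2\log k'/k'$ and $t=3\log k'/k'$. Put $s=s_k+g$. For some constant $C$, the real part of $s$ is positive when $t\le-C/k$. So $s$ extends over the rest of $U$ without zeros.

We have $\bar\partial s=O(1)$ along the zero set. There are two kinds of zeros in the collar.

- If $g<\eta$, then $|s_k|<\eta$. Hence $\nabla s|_{\mathcal C}=\nabla s_k|_{\mathcal C}$ has size at least $\eta\sqrt k$.
- If $g\ge\eta$, then $|\nabla s|$ has order $k$.

Outside the collar $s=s_k$. Hence $s$ is positive, and (i) holds.

**Step 3: an isotopy.** Where $g\ge\eta$, the zero set is given by
$$\operatorname{Im}s_k=0,\qquad k't=b(-\operatorname{Re}s_k),\qquad b=-\log .$$
Since $ds_k=\nabla s_k+ik's_k\lambda$, the differentials of these two equations are
$$k'(\operatorname{Re}s_k)\lambda+O(\sqrt k)\qquad\text{and}\qquad k'dt+O(\sqrt k).$$
This remains true for any fixed smooth function $b$. The solution set then has tangent spaces close to $\mathcal C$, so it is symplectic. Deform $b$ linearly, keeping it fixed on $(0,3\eta/2]$, to a nonnegative function that vanishes on $[1/4,\infty)$. The hypersurface now misses $\{t<0\}$, and in the collar it lies on $\partial_+U$ wherever $|s_k|\ge1/4$.

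Within distance $c/\sqrt k$ of $\Gamma\times\{z\}$ we have $|s_k|>1/4$. There the hypersurface lies in $P\times\partial D$ and is a union of graphs over $P$. The argument of $s_k$ lies in $(-\pi/2,\pi/2)$ on $\Gamma\times\{z\}$, and it increases along $\partial D$ at a rate of order $k$. So one graph is defined over a whole neighbourhood of $\Gamma$ and lies within $O(1/k)$ of $P\times\{z\}$.

Slide this graph along the circles $\{x\}\times\partial D$ until it agrees with $P\times\{z\}$ near $\Gamma$. During the slide all the graphs remain graphs, and so they remain symplectic. Call the resulting hypersurface $S$.

An isotopy of closed symplectic submanifolds extends to an ambient symplectic isotopy [1], and we carry the section along. Now shrink $P$. Replace $D$ by a slightly smaller disc together with a thin neighbourhood of the radius that ends at $z$. This gives the required boxes. The framing condition holds because the derivative of $s_k+g$ along $\partial D$ is nearly an imaginary multiple of the unit section.

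**Step 4: statement (ii).** Carry out Step 2 in $V\times S^2$, using the domain $U\times D^2$ with rounded corners. Choose the almost complex structure to be a product along $V\times\{0\}$. Start from the product of $s_k$ with a peak section at $0\in S^2$, and use perturbations small enough to keep the properties of the restriction to $V\times\{0\}$. Then apply the isotopy of Step 3 to the first factor. ∎

## 4 Adding genus along a hypersurface

In this section we replace the normal discs of a symplectic hypersurface by copies of $\Sigma$. The underlying smooth operation comes from Petrie's equivariant map of degree one [20].

Let $S\subset V$ be a closed symplectic hypersurface with normal bundle $N$. Let $q$ be a positive section of $N^{2r}$ whose zero set $H$ meets every component of $S$. Choose a connection on $N$. A tube around $S$ is then a disc bundle in $N$ with the usual coupling form. Give a neighbourhood of the zero section in $N^2\oplus N^r$ the coupling form of the same connection.

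The circle acts on $\mathbb C^2$ with weights $(2,r)$, and it acts freely on the punctured cusp $\{y^2=x^r\}\setminus0$. So the punctured cusp is equivariantly symplectomorphic to $\mathbb C\setminus0$, with the same moment map. This identifies the punctured tube with the bundle of punctured cusps. Replace the tube by
$$\{\,y^2-x^r=\varepsilon\chi q\,\}\subset N^2\oplus N^r .$$
Here $\chi$ is a radial cutoff equal to $1$ near the zero section, and $\varepsilon$ is small. We call the result $V'$ the *modification* of $V$ along $(S,q)$.

The function
$$h(x,y)=y\,\bar x^{(r-1)/2}$$
has weight one. It maps the cusp homeomorphically to $\mathbb C$, and is a diffeomorphism away from $0$. After a radial reparametrization it defines a degree one map $c\colon V'\to V$, equal to the identity outside the tube.

**Lemma 4.1.** *If the tube is thin and $\varepsilon$ is small, then $V'$ is symplectic, with class $c^*[\omega]$.*

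*Proof.* We show that $G=y^2-x^r-\varepsilon\chi q$ is positive. The quantity $\{\nabla G\}$ is the sum of a vertical and a horizontal term. Where $\chi\ne1$ we are away from the zero section, and positivity holds for small $\varepsilon$.

Where $\chi=1$, the vertical term is a positive multiple of $|d(y^2-x^r)|^2$, and the horizontal term is $\varepsilon^2\{\nabla q\}$. The latter is positive over a neighbourhood of $H$. Outside that neighbourhood, Euler's identity gives
$$|d(y^2-x^r)|\ge\mathrm{const}\cdot\varepsilon/|(x,y)|$$
at the zeros of $G$. So the vertical term dominates if the tube is thin.

The form on $V'$ is the restriction of a closed form on the union of $V$ with a ball bundle in $N^2\oplus N^r$. This union deformation retracts to $V$, which gives the statement about the class. ∎

The modifications along $(S,e^{i\theta}q)$ form a symplectic fibration over the circle. Denote its monodromy by $\varphi$. It is supported in the tube, and $c\varphi\simeq c$. By Moser's theorem, this fibration is unchanged by deformations of the choices, including homotopies of $q$ through positive sections.

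The construction is compatible with fibrations in the following sense.

**Lemma 4.2.** *Let $w$ be a proper map from an open subset of $V$ to a domain in $\mathbb C$, with $dw$ positive. Suppose that $S$ is cut out by a positive section that is also positive on each fibre. Over a compact set, $w$ can be deformed near $S$, keeping $dw$ positive and $w|_S$ fixed, so that it is constant on small normal discs. Wherever $q$ is positive on the fibres of $w|_S$, the modification is then fibred by the modifications of the fibres.*

*Proof.* The hypothesis says that $S$ meets the fibres positively in symplectic submanifolds, so $\{dw|_{TS}\}>0$. We also have $\{dw|_{TS}\}+\{dw|_N\}>0$. Hence
$$\{dw|_{TS}\}+\rho^2\{dw|_N\}>0\qquad(0\le\rho\le1).$$
Replace $w(b,v)$ by $w(b,\rho(|v|)v)$, where $\rho$ rises from $0$ to $1$ in a thin tube and $|v|\rho'$ is small. The last statement is Lemma 4.1 applied to each fibre. ∎

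We can therefore also modify a compact domain whose boundary is a union of fibres. The next lemma applies to such domains as well. Let $\mathcal H$ be the local system on $S\setminus H$ with stalk $H_1(\Sigma;\mathbb Z)\otimes\Lambda$.

**Lemma 4.3.** *The map $c$ is an isomorphism on $\pi_1$, and*
$$K_i(c)\cong H_{i-1}(S\setminus H;\mathcal H).$$
*The endomorphism $\varphi-1$ is invertible on $K_*(c)$. If $S$ is closed of dimension $2j-2$ and $q$ is a uniformly transverse AH section, then $K_i(c)=0$ for $i<j$.*

*Proof.* It suffices to compare the new tube with $S$. Over a neighbourhood $\nu H$ of $H$, the new tube is a bundle over $H$ with contractible fibres. Over the rest of $S$ it is a $\Sigma$–bundle. Van Kampen's theorem gives the first claim.

A meridian of $H$ acts on $\mathcal H$ by $\zeta$, so $H_*(\partial\nu H;\mathcal H)=0$. The formula now follows from the Mayer–Vietoris sequence. The map $\varphi$ acts through the automorphism $\zeta$ of $\mathcal H$, so $\varphi-1$ is invertible.

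In the last case, $S\setminus H$ has homotopy dimension at most $j-1$ by Theorem 2.3(c). Since $\partial\nu H$ is acyclic, duality gives
$$H_i(S\setminus H;\mathcal H)\cong H^{2j-2-i}(S\setminus H;\mathcal H)=0\qquad(i<j-1).\ ∎$$

Now let $S$ come from Proposition 3.1. Call $q$ *flat on the boxes* if it is a nonzero constant in the product framing over each $P\times\{z\}$. For large $r$, Lemma 2.4 and Theorem 2.3(a) give a uniformly transverse AH section with positive real part on the sets $\Gamma\times\{z\}$. Shrink $P$. A homotopy supported away from $H$ then makes the section flat on the boxes.

Using the product connection and tube over $P$, each box becomes a symplectic product $P\times\Sigma$ in $V'$. We may *reroute* a sheet $\ell_i\times\gamma_i$ by replacing $\gamma_i$ with another embedded arc $\gamma_i'\subset\Sigma$ that agrees with it near the ends. The result is still Lagrangian.

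The classes $\alpha=[\gamma_1'-\gamma_1]$ and $\beta=[\gamma_2'-\gamma_2]$ can be any primitive classes or zero. Orient the arcs so that $\gamma_1\cdot\gamma_2=1$. If $\alpha\cdot\beta=-1$, the new arcs can be taken disjoint, and **the double point disappears**. Indeed, a one-holed torus contains disjoint arcs with interleaved ends, and the mapping class group of $\Sigma$ acts transitively on such pairs $(\alpha,\beta)$.

## 5 Highly connected maps from symplectic manifolds

From now until the end of Section 7, $X$ and $a$ are as in Theorem 1.2. Orient $X$ so that $a^n>0$, and let $\mathcal L$ be the line bundle on $X$ with Chern class $a$. In this section we realize $X$ below the middle dimension.

**Proposition 5.1.** *There are a closed symplectic manifold $X_1$ and an $n$–connected degree one map $f\colon X_1\to X$ such that $[\omega]=f^*a$. The complex bundle $TX_1$ is trivial on every $n$–sphere that is null-homotopic in $X$.*

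We first set up the bordism groups used in the proof. Let $\xi$ be a virtual complex bundle on $X$. A *$\xi$–manifold* is a manifold $V$ with a map $f$ to $X$ and a stable real isomorphism $TV\cong f^*\xi$. It inherits a stable complex structure. Call it *symplectic* if this structure comes from a symplectic form in the class $f^*a$.

Write $\Omega_d(\xi)$ for the bordism group. Taking the zero set of a section of $f^*\mathcal L$ defines
$$\Delta\colon\Omega_d(\xi)\to\Omega_{d-2}(\xi-\mathcal L).$$

The map $(y^2-x^r,h)\colon\mathbb C^2\to\mathbb C^2$ is proper and has degree one. For generic sections $q$ and $s$ over $V$, consider the equations
$$y^2-x^r=q,\qquad h(x,y)=s\tag{2}$$
in the total space of $\mathcal L^{2k}\oplus\mathcal L^{rk}$. They define a homomorphism
$$\Theta\colon\Omega_d(\xi)\to\Omega_d(\xi+\mathcal L^{2k}+\mathcal L^{rk}-\mathcal L^{2rk}-\mathcal L^k).$$
It commutes with $\Delta$ and preserves the image of the fundamental class in $H_d(X;\mathbb Z)$.

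A modification along the zero set of $s$ has the form (2), with $\varepsilon\chi q$ in place of $q$. Its stable complex structure is the one induced by (2). To see this, deform $dh$ and $\nabla s$ linearly to their complex linear parts. The derivative of (2) remains surjective: near $S$ because of $\nabla s$, and elsewhere because $dh$ preserves orientation on the tangent line of the cusp.

We also need one standard cobordism. Let $B=D^*S^{j-1}\times D^2$. Its boundary is the open book with page $D^*S^{j-1}$ and trivial monodromy. Let $S_-$ be the sphere given by the open book with the same page and a negative Dehn twist. It is overtwisted [5].

A Weinstein handle attached along the zero section of a page adds a positive twist to the monodromy [17]. One such handle gives a cobordism $C$ from $S_-$ to $\partial B$. A second turns $B$ into the standard ball. Let $C^+$ be the union of $C$ and the second handle. It is a Weinstein cobordism from $S_-$ to the standard sphere.

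The cocore of the first handle and the core of the second are Lagrangian discs with the same Legendrian boundary in $\partial B$. So the complex framing that $B$ receives from the ball extends over $C$.

*Proof of Proposition 5.1.* We first prove the following by induction on $j$, for $1\le j<n$.

> For some $\xi$ there is a class $u\in\Omega_{2n}(\xi)$ of degree one such that $\Delta^{n-j}u$ has a connected symplectic representative whose map to $X$ is $(j-1)$–connected.

The reduction of the Spivak fibration gives a class $u$ of degree one, by transversality. Represent $\Delta^{n-1}u$ by a connected surface. The class $a$ is positive on it. Adding an even multiple of $\mathcal L^{-1}-\mathcal L$ to $\xi$ leaves the oriented real bundle unchanged. In this way we make the Chern number of the surface at most its Euler characteristic. Both numbers are even, and adding trivial handles makes them equal. The surface is then symplectic, which settles $j=1$.

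Now let $2\le j\le n$, and let $V_0$ be the representative found for $j-1$.

**Step 1: an almost complex manifold.** The class $\Delta^{n-j}u$ has a representative $V$ in which $V_0$ is the zero set of a section of $\mathcal L$. To obtain it, attach the disc bundle of $\mathcal L$ over a bordism between the two zero sets.

The complement $W$ of a tube around $V_0$ maps to the circle bundle $S(\mathcal L)$ over $X$. Make this map $j$–connected by surgery in the interior of $W$ [30, Theorem 1.2]. Then $\pi_1V=\pi_1X$. The exact sequence
$$H_i(S(\mathcal L),W)\to H_i(X,V)\to H_{i-2}(X,V_0)$$
shows that $V\to X$ is $j$–connected.

The stable complex structure of $V$ comes from an almost complex structure extending the one near $V_0$ exactly when the even integer $\chi(V)-c_j[V]$ vanishes. This is the single obstruction, which lies in $H^{2j}(V,V_0;\mathbb Z)=\mathbb Z$ (see [28]). If $j<n$, we remove it by connected sums with null-bordant framed copies of $S^j\times S^j$ or $S^{j-1}\times S^{j+1}$. The map to $X$ stays $(j-1)$–connected.

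For $j=n$ we must keep $n$–connectivity, but the bordism class no longer matters. A summand $S^n\times S^n$ raises $\chi-c_n$ by $2$. To lower it, use a closed $(n-1)$–connected almost parallelizable manifold whose form is a multiple of $\pm E_8$. After doubling, it is stably complex, with $|c_n|=|p_{n/2}|/2$. The signature theorem gives $|p_{n/2}|\ge3b_n$. So with one of its two orientations, this summand changes $\chi-c_n$ by $b_n-c_n<0$. The stable isomorphism $TV\cong f^*\xi$ persists away from a point.

**Step 2: a symplectic manifold with concave boundary.** The tube around $V_0$ is symplectic, and its boundary $Q$ is a concave Boothby–Wang manifold. Join $W$ to the top of $S_-\times I$ by a 1–handle. This gives an almost symplectic cobordism from $S_-$ to $Q\#S_-$, and Theorem 2.5 makes it Liouville. Attach the handles of $C^+$ to return to $Q$. After scaling and adding a piece of the symplectization, glue on the tube.

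We obtain a symplectic manifold $V^\flat$ with concave boundary $S_-$. Its class is dual to $V_0$, so it equals $f^*a$. As an almost complex manifold, $V^\flat$ is $V$ with a ball replaced by $C^+$, and $f$ is constant on $C^+$. Removing $C$ and gluing in $B$ recovers $V$.

**Step 3: closing up.** The core of $C$ is formally Lagrangian for the new form. It lies in the exact part and has Legendrian boundary. So Theorem 2.6 deforms it to an immersed Lagrangian disc. Apply Proposition 3.1, modify along a uniformly transverse AH section made flat on the boxes, and reroute to remove every double point.

A neighbourhood of the union of $S_-$ with the resulting embedded disc is a new copy of $C$. Remove it, and fill the concave boundary by $B$ together with a piece of the symplectization. This gives a closed symplectic manifold $V''$.

We check that the new copy of $C$ has the same map to $X$ and the same framing as the old one, up to homotopy relative to $S_-$. This holds for the immersed disc by construction. Rerouting does not change the homotopy class of the image under $c$. On a band $\ell_i\times I$ it changes the framing by a loop in the stable unitary group that depends only on the $I$–coordinate. Since $\ell_i$ separates the disc, the resulting map from the disc factors through $I$, with the boundary going to one endpoint. It is therefore null-homotopic relative to the boundary.

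Consequently $f$ and the stable bundle isomorphism extend over $B$. For $j<n$, the manifold $V''$ is bordant to $(V^\flat)'\cup(-C)\cup B$, which represents $\Theta[V]=\Delta^{n-j}\Theta u$. Since $H^1(B)\to H^1(\partial B)$ is onto, the symplectic class of $V''$ is $f^*a$.

Smoothly, $V''$ is obtained from $(V^\flat)'\cup D^{2j}$ by surgery on the $j$–sphere that closes up the embedded disc. By Lemma 4.3, $V''\to X$ is $(j-1)$–connected. This completes the induction.

Finally let $j=n$. The cocore of $C$ and the core of the second handle of $C^+$ form a sphere that is null-homotopic in $X$. It meets the original core once. So its image under $c^!$ is a kernel class that has intersection $\pm1$ with the sphere of the surgery. Surgery on such a sphere preserves $n$–connectivity [30, Chapter 5]. Take $X_1=V''$. Away from a point its stable tangent bundle is pulled back from $X$, which gives the last assertion. ∎

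## 6 Dehn twists and mapping tori

In this section we construct symplectomorphisms whose mapping tori have no extra homology.

**Proposition 6.1.** *Let $f$ and $W$ be as in Lemma 2.1. Suppose that $W$ is a closed integral symplectic manifold, or a domain with fibred boundary in one. Suppose that $TW$ is trivial on spheres representing $K_j(f)$. Then the interior of $W$ contains an immersed Lagrangian union of spheres $L$ with the following property.*

*Let $S$ be given by Proposition 3.1 for $L$. Let $c\colon W'\to W$ be a modification along $(S,q)$, with $q$ flat on the boxes. Then $W'$ contains embedded Lagrangian spheres $L_0,\dots,L_m$, null-homotopic in $X$, with Dehn twists $\tau_i$, such that:*

(a) *$\tau_1\cdots\tau_m\varphi-1$ is invertible on $K_*(fc)$;*

(b) *$\langle L_i,L_0\rangle=0$ and $\langle\varphi L_i,L_0\rangle=\pm1$ for $i\geq1$;*

(c) *$m$ is even if $j$ is even.*

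Different spheres $L_i$ are allowed to intersect.

*Proof.* **The immersed spheres.** Put $K=K_j(f)$. Choose generators $e_1,\dots,e_p$ whose module of relations $R_0\subset\Lambda^p$ is free, of rank $d$ say. This is possible because $K$ is stably free and we may add zero generators. Represent the $e_i$ by immersed Lagrangian spheres, using Theorem 2.6.

Put $m=p+d$. For $i=0$ and for $p<i\le m$, take a Whitney sphere in a Darboux ball. It has one double point and class $e_i=0$.

A Hamiltonian isotopy supported near a path moves a Whitney sphere across another sphere. This creates a double point with any prescribed element of $\pi_1X$, and it creates no self-intersections. We make the finitely many such moves that are called for below. They depend only on $R_0$. This defines $L$.

If $j$ is even, each $e_i$ has even integral self-intersection, because its normal Euler number is $\pm2$. So $\mathbb Z\otimes_\Lambda K$ is an even unimodular lattice, and its rank $p-d$ is even. This proves (c).

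**A criterion for (a).** Suppose that the spheres have been rerouted so that each is embedded. Write
$$K_j(fc)=K\oplus K_j(c),$$
identifying $K$ with $c^!K$. The immersed spheres miss the tube, so they represent the classes $e_i$, and $\varphi$ fixes $K$. We have $L_i=e_i+k_i$, where $k_i\in K_j(c)$ is a sum of translates of classes $[\ell\times\alpha]$ from the boxes. Outside degree $j$, statement (a) is Lemma 4.3.

Let $x=(x_1,x_2)$ have degree $j$. Then $\tau_1\cdots\tau_m\varphi x=\varphi x+\sum t_iL_i$, where the $t_i\in\Lambda$ are determined by
$$\langle\varphi x,L_i\rangle=\kappa t_i-\sum_{l>i}t_l\langle L_l,L_i\rangle .$$
Put $A=\varphi(\varphi-1)^{-1}$ on $K_j(c)$, and define
$$b_{li}=\langle Ak_l,k_i\rangle+\begin{cases}0&l<i,\\ \kappa&l=i,\\ -\langle L_l,L_i\rangle&l>i.\end{cases}$$
The equation $(\tau_1\cdots\tau_m\varphi-1)x=(y_1,y_2)$ is equivalent to the system
$$\sum_it_ie_i=y_1,\qquad(\varphi-1)x_2=y_2-\sum_it_ik_i,\qquad\langle x_1,e_i\rangle=\sum_lt_lb_{li}-\langle Ay_2,k_i\rangle .$$

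The first equation determines $t$ modulo the relation module $R=R_0\oplus\Lambda^d$. The second determines $x_2$ from $t$. Since the form on $K$ is nonsingular, the third has a solution $x_1$, necessarily unique, exactly when its right side annihilates $R$. So (a) holds if the sesquilinear form $b$ is nonsingular on $R$.

**The choice of arcs.** On the classes from a box, $\varphi$ acts by $\zeta$. Since $\ell\cdot\ell=0$, a sheet pairs only with the other sheet in its box. Suppose that a double point contributes $\iota\in\pm\pi_1X$ to the intersection of two immersed spheres, and that we reroute its sheets by $\alpha$ and $\beta$. Its contributions to $\langle k_l,k_i\rangle$, $\langle\varphi k_l,k_i\rangle$ and $\langle Ak_l,k_i\rangle$ are
$$\iota\,(\alpha\cdot\beta),\qquad\iota\,(\zeta\alpha\cdot\beta),\qquad\iota\,\sigma(\alpha,\beta).$$

Remove every self-intersection using $(\alpha,\beta)=(\delta,\delta')$ or $(\delta',-\delta)$. For a Whitney sphere $\iota=\pm1$, and
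$$b_{ii}=\kappa+\iota\big(\sigma(\alpha,\beta)-(-1)^j\sigma(\beta,\alpha)\big).$$
If $j$ is odd, one of the two choices makes this zero, by (1). If $j$ is even, it equals $\kappa-\iota$. This is zero because $-2\kappa=\langle L_i,L_i\rangle=-2\iota$.

If no other double point is rerouted, then $b_{li}=0$ whenever $l>p$ or $i>p$. Now take $i\le p<l$, and reroute a double point of these two spheres by $(\delta,\pm\delta)$. By (1), this adds $v=\pm\iota$ to $b_{li}$, with a sign that we may choose. It adds $-(-1)^j\bar v$ to $b_{il}$, and it changes no other entry.

So the entries $b_{li}$ with $i\le p<l$ can be prescribed arbitrarily. Since $R_0$ is a free direct summand of $\Lambda^p$, we can choose them to pair $\Lambda^d$ perfectly with $R_0$. The matrix of $b$ on $R_0\oplus\Lambda^d$ is then
$$\begin{pmatrix}*&\pm I\\ I&0\end{pmatrix},$$
which proves (a).

Finally, for each $i\ge1$, reroute by $(\delta,\delta)$ one double point of spheres $i$ and $0$ that has $\iota=\pm1$. This leaves $b$ unchanged, and by (1) it gives (b). ∎

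Next we place a mapping torus in a closed symplectic manifold. Write $S^2=\mathbb C\cup\infty=D_+\cup D_-$, where $D_+$ is the unit disc.

**Proposition 6.2.** *There are a closed integral symplectic manifold $E$ and a degree one map $(f,w)\colon E\to X\times S^2$ with the following properties.*

(a) *Near the unit circle, $w$ is a fibration with $dw$ positive. The fibres have symplectic class $f^*a$ and fundamental group $\pi_1X$.*

(b) *The map from $M=w^{-1}(S^1)$ to $X\times S^1$ is a $\Lambda$–equivalence.*

(c) *The maps from $E_\pm=w^{-1}(D_\pm)$ to $X\times D_\pm$ are $(n+1)$–connected.*

*Proof.* Apply Proposition 6.1 to $X_1$. Use Proposition 3.1(ii), so that $S=\tilde S\cap(X_1\times\{0\})$ for a hypersurface $\tilde S\subset X_1\times S^2$. Take $r$ large, and let $X_2$ be the modification along a uniformly transverse AH section $q$ made flat on the boxes. The map $f\colon X_2\to X$ is $n$–connected.

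**The monodromy.** Consider the group of automorphisms of $H_*(X_2)$ generated by $\varphi$ and the $\tau_i$. By Proposition 6.1(b), $\tau_0$ commutes with $\tau_i$ and satisfies the braid relation with $\varphi\tau_i\varphi^{-1}$. Modulo the normal closure of $\varphi$, it follows that $\tau_i=\tau_0$.

The $\tau_i$ are reflections and $m$ is even. So $\tau_1\cdots\tau_m\varphi$ lies in that normal closure. Hence there is a symplectomorphism
$$\psi=\prod_\nu T_\nu\,\varphi^{\pm1}\,T_\nu^{-1},\tag{3}$$
with each $T_\nu$ a word in $\varphi$ and the twists, such that $\psi-1$ is invertible on $K_*(f)$. Note that $fT_\nu\simeq f$.

**Fillings for $\varphi$ and $\varphi^{-1}$.** Let $w$ be the coordinate of $S^2$, regarded also as a section of $\mathcal O(1)$. Let $\tilde N$ be the normal bundle of $\tilde S$. Choose AH sections $q_\pm$ of $\tilde N^{2r}\otimes\mathcal O(\mp1)$ that are uniformly transverse along $\tilde S$ and along $S$.

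Apply Lemma 4.2 near $w=0$. For small $\rho$, let $G_\pm$ be the modification of $\{|w|\ge\rho\}\cong X_1\times D^2$ along $(\tilde S,w^{\pm1}q_\pm)$. By Theorem 2.3(b), the restrictions $q_\pm|_S$ are homotopic to $q$ through positive sections. So the boundaries of $G_+$ and $G_-$ are the mapping tori of $\varphi$ and $\varphi^{-1}$, in some order, with their natural maps to $X$. On these boundaries the symplectic class is $f^*a$.

We claim that the pairs $(G_\pm,X_2)$ are $n$–connected. Let $O$ be the part of $\tilde S$ where $|w|\ge\rho$ and $q_\pm\ne0$. It has dimension $2n$. Apply Morse theory to a small perturbation of $-\log|q_\pm|$ on $O$.

By Theorem 2.3(c), interior critical points have index at most $n$. A critical point on the boundary is also critical on its fibre, which is close to $S$. So the Hessian there is positive on a subspace of dimension $n-1$, and the index is again at most $n$. Thus $O$ has homotopy dimension at most $n$.

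Both the boundary of $O$ and its end along $\{q_\pm=0\}$ are $\mathcal H$–acyclic, since they are circle bundles whose fibres act by $\zeta^{\pm1}$. Duality gives $H_i(O;\mathcal H)=0$ for $i<n$. By Lemma 4.3, $G_\pm\to X_1$ is $(n+1)$–connected. Since $X_2\to X_1$ is $n$–connected, the claim follows.

**Assembly.** Remove from $D_+$ one disc for each factor of (3). Over what remains, take the flat $X_2$–bundle with these factors as monodromies around the holes and with $\psi$ around $S^1$. Up to homotopy it is a union of mapping tori of $\varphi^{\pm1}$, joined along one fibre by the maps $T_\nu$. Since $fT_\nu\simeq f$, their maps to $X$ fit together.

Extend the bundle and its map to $X$ over $D_-$, minus the corresponding holes, by reflection. Make the total space symplectic by Lemma 2.2, and fill each hole with the appropriate $G_\pm$. This gives $E$ and proves (a). Statement (b) follows from the Wang sequence.

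Each $E_\pm$ is, up to homotopy, a union of copies of $G_+$ and $G_-$ along $X_2$. So $(E_\pm,X_2)$ is $n$–connected. The surjection $H_n(X_2)\to H_n(E_\pm)$ kills the image of $\psi-1$, which contains $K_n(f)$. This proves (c).

In particular $H^2(E;\mathbb R)=H^2(X\times S^2;\mathbb R)$. So adding area to the base makes the symplectic class integral. ∎

## 7 The six–manifold $Y$ and the homotopy equivalence

In this section we prove Theorem 1.2. Let $T_\pm$ be 2–tori with unit complex coordinates $(u_\pm,v_\pm)$, and put $T^4=T_+\times T_-$. On $S^2$ put $\rho=\log|w|$. For $b>0$ consider the symplectic tori
$$\Pi_\pm=\{\rho=\mp2b,\ \ w/|w|=v_\pm\}\subset S^2\times T_\pm .$$
The hypersurfaces $\Pi_+\times T_-$ and $\Pi_-\times T_+$ in $S^2\times T^4$ are disjoint. Fix trivializations of the normal bundles of $\Pi_\pm$.

Let $E(1)$ be the rational elliptic surface, and let $E(1)^\circ$ be the complement of a tube around a regular fibre. The latter is simply connected. Define $Y$ by replacing
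$$\Pi_\pm\times T_\mp\times D^2\qquad\text{with}\qquad\Pi_\pm\times E(1)^\circ .$$
These are symplectic sums in the sense of Gompf [14], and the result is modelled on Schoen's fibre product of two rational elliptic surfaces [26]. The manifold $Y$ does not depend on $b$. It is simply connected, because the two meridians and the loops of $T_+$ and $T_-$ die in the new pieces.

*Proof of Theorem 1.2.* Take $E$ from Proposition 6.2. Since $n+1$ is odd, every complex bundle of rank $n+1$ on $S^{n+1}$ is trivial. So Proposition 6.1 applies to $E_+$ and to $E_-$.

Apply Proposition 3.1(i) to the union of the two resulting immersions and the hypersurface $M$. We obtain $S\subset E$ with normal bundle $N$. By Lemma 4.2, we may assume that near $M$ the map $w$ is constant on small normal discs of $S$.

**Step 1: a family of sections.** Choose $J$ on $S$ so that $dw$ is complex linear along $S\cap M$. For large $r$, choose AH sections $q'$ of $N^{2r}\otimes w^*\mathcal O(-1)$ and $q''$ of $N^{2r}$ with the following properties.

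- The section $q'$ is uniformly transverse along $S$.
- Both $q'$ and the pair $(q',q'')$ are uniformly transverse along the fibres of $S\cap M$.

As in Section 4, we also make $q'$ flat on the boxes. Now fix $r$.

At a point of $S\cap M$ where $q'=0$, every nontrivial complex combination of $dw$ and $\nabla q'$ is positive. If $q''$ vanishes there too, the same holds for $dw$, $\nabla q'$ and $\nabla q''$. Indeed, $dw$ is complex linear and vanishes on the fibre. A unit combination of the other derivatives has bounded antilinear part, and its restriction to the fibre has size of order $\sqrt r$.

Choose $b$ so small that the following holds over the annulus $\mathcal A=\{|\rho|\le3b\}$: the map $w$ is a fibration as in Lemma 4.2, the section $q'$ is positive on the fibres, and there are no boxes or spheres. From now on, $D_\pm$ and $E_\pm$ denote the slightly smaller pieces that lie outside $\mathcal A$.

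Let $\chi_+(\rho)$ be a cutoff with values in $[0,1]$, equal to $1$ for $\rho\le b/2$ and to $0$ for $\rho\ge b$. Put $\chi_-(\rho)=\chi_+(-\rho)$. The section
$$o=u_+\chi_+-u_-\chi_-w$$
of $\mathcal O(1)$ vanishes only at $w=u_+/u_-$. Define
$$q=o\,q'+\epsilon\,u_+\chi_+\chi_-\,q'' .\tag{4}$$

We claim that, for small $\epsilon>0$, this is a positive section on $S$ for all $u_\pm$. If not, take nonpositive zeros with $\epsilon\to0$ and pass to a limit point $x$. There $oq'=0$.

If only one factor vanishes at $x$, the derivatives converge to a positive covector. If both vanish, then $x\in M$, and in local trivializations
$$dq=q'\,do+o\,dq'+\epsilon u_+\,dq'' .$$
Normalize the three coefficients and pass to a subsequence. If $q''(x)=0$, the limit is a nontrivial combination of $dw$, $dq'$ and $dq''$. If $q''(x)\ne0$, then $|oq'|=\epsilon|q''|$ shows that the last coefficient is negligible. The limit is then a nontrivial combination of $dw$ and $dq'$.

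In every case the limit is positive. Positivity is an open condition, so this is a contradiction.

**Step 2: the symplectic manifold.** Give $E\times T^4$ the product form in which $T_\pm$ have area $t$. The functions $u_+$ and $u_-$ Poisson commute. So $q$ is a positive section on $S\times T^4$, and the estimates of Lemma 4.1 do not depend on $t$. Let $Z_0$ be the modification of $E\times T^4$ along $(S\times T^4,q)$. We change $Z_0$ in two ways.

For $\rho\le-b$ we have $q=u_+q'$, and for $\rho\geq b$ we have $q=-u_-wq'$. So the part of $Z_0$ over $D_\pm\times T^4$ is the product of $T^3$ with the mapping torus of $\varphi$ on a modification $E_\pm'$. The hypersurface $\{u_\pm=1\}$ in this part is $E_\pm'\times T^3$, with the product 2–form. Cut along it and reglue using the twists from Proposition 6.1, so that the monodromy becomes $\tau_1\cdots\tau_m\varphi$. The twists have support in the interior of $E'_\pm$, so the result is symplectic. By §2.1, the map to $X\times S^2\times T^4$ survives.

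Near $\rho=\mp2b$, the manifold is a product with $T_\mp$. The other factor fibres over an open subset of $S^2\times T_\pm$ with symplectic fibres, by Lemma 4.2. Let $Q_\pm$ be the preimage of $\Pi_\pm$ in that factor. Since $\Pi_\pm$ projects diffeomorphically to $T_\pm$, the hypersurface $Q_\pm$ is symplectic for large $t$. Its normal bundle inherits a trivialization from that of $\Pi_\pm$.

Take the symplectic sums with $Q_\pm\times E(1)$. They replace
$$Q_\pm\times T_\mp\times D^2\qquad\text{with}\qquad Q_\pm\times E(1)^\circ .$$
Call the resulting closed symplectic manifold $Z$. On the new pieces, take the product of $Q_\pm\to X\times\Pi_\pm$ with the identity. This defines a map $g\colon Z\to X\times Y$.

**Step 3: $g$ is a homotopy equivalence.** Cut $Y$ along $\rho=\pm b$, along $\rho=\pm3b$, and along the boundaries of the two new pieces. Over the central piece, $g$ is an isomorphism on $\pi_1$ by Lemma 4.3. Over every other piece and every interface, $g$ is a map of fibre bundles that is an isomorphism on the fundamental groups of the fibres. By van Kampen's theorem, $\pi_1Z=\pi_1(X\times Y)=\pi_1X$.

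We now check homology, piece by piece.

- *Over $D_\pm\times T^4$.* The map is a $\Lambda$–equivalence by Proposition 6.1(a) and the Wang sequence.

- *Over $\mathcal A\times T^4$, before the sums.* The map factors through $w^{-1}(\mathcal A)\times T^4$. The second factor is a $\Lambda$–equivalence by Proposition 6.2(b). For the first, note that multiplying both $u_+$ and $u_-$ by $e^{i\theta}$ multiplies (4) by $e^{i\theta}$. So the complement of $\{q=0\}$ in the hypersurface is a product with a circle that acts on $\mathcal H$ by $\zeta$. Its $\mathcal H$–homology vanishes, and Lemma 4.3 shows that the first factor is a $\Lambda$–equivalence. The same argument applies over $\partial\mathcal A\times T^4$.

- *The pieces involved in the sums.* The map $Q_\pm\to X\times\Pi_\pm$ factors through $M\times S^1$. It is a $\Lambda$–equivalence by the same argument, using the circle $u_\pm$. Hence so are its products with $T_\mp\times D^2$, with $T_\mp\times S^1$ and with $E(1)^\circ$.

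By the Mayer–Vietoris sequence, $g$ is a $\Lambda$–equivalence. Since $\Lambda$ is the group ring of $\pi_1(X\times Y)$, Whitehead's theorem shows that $g$ is a homotopy equivalence.

Finally, a fibre over a point with $\rho=3b$ is a modification of $X_2$. Its symplectic class is the pull-back of $a$, and it maps to $X$ with degree one. So the symplectic class of $Z$ restricts to $a$ on $X$. ∎

## 8 Direct factors of symplectic manifolds

*Proof of Theorem 1.1.* Clearly (Y) implies (F).

Assume (F). Both $X$ and $F$ are dominated by a closed manifold. Their product is a Poincaré complex, so they are Poincaré complexes too [15]. The Spivak fibration of the product restricts to that of $X$. Hence $X$ is orientable, and its Spivak fibration has a complex reduction.

By the Künneth formula, the symplectic class has the form $a+\sum\alpha_i\times\beta_i+a'$, where $a\in H^2(X;\mathbb R)$, $\alpha_i\in H^1(X;\mathbb R)$, and the other classes come from $F$. Its top power is nonzero. So some monomial in $a$ and the $\alpha_i$ spans the top cohomology of $X$. By multilinearity, the same is true of a product of rational classes. This is (P).

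Assume (P). By polarization, there are integral classes $\alpha_1,\dots,\alpha_s$ of degree one and $a$ of degree two such that some product $\alpha_1\cdots\alpha_s\,a^p$ spans the top rational cohomology. Let $\theta_1,\dots,\theta_s$ be a basis of $H^1(T^s;\mathbb Z)$. The class $a+\sum\alpha_i\times\theta_i$ on $X\times T^s$ has nonzero top power.

Multiply by one or more copies of $T^2$, adding their area classes, until the dimension is divisible by four and is at least eight. The product of a finitely dominated space with a circle has the homotopy type of a finite complex [19]. So Theorem 1.2 applies and gives (Y). ∎

Closed oriented manifolds of dimensions three and four are stably almost complex. For them, (P) becomes a condition on a single Betti number.

**Corollary 8.1.** *A closed connected oriented 3–manifold is a homotopy direct factor of a closed symplectic manifold if and only if $b_1>0$. A closed connected oriented 4–manifold is one if and only if $b_2>0$. In the second case the other factor can be taken to be $S^2\times S^2\times Y$.*

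This includes $\#^3\mathbb{CP}^2$, which is not symplectic [27]. It also includes $S^1\times M^3$ whenever $b_1(M)>0$, although that manifold is symplectic only if $M$ fibres over the circle [12].
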